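\documentclass[11pt]{article}

\usepackage[a4paper,textwidth=15cm,textheight=23cm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\rl}{\rightleftharpoons}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Nonexistence of global mild solutions for reaction--diffusion systems with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}
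\maketitle

\begin{abstract}
Let $A$ describe linear diffusion with no-flux boundary conditions, and let
$f$ be given by reversible mass-action kinetics in detailed balance. The
problem
\[
 u'(t)+Au(t)=f(u(t)),\qquad u(0)=u^0,
\]
has global renormalized solutions. It has been an open question whether it
has global weak solutions, that is, mild solutions in $L^1$. We show that the
answer is negative, already in one space dimension. For any two distinct
diffusion coefficients we construct a network, all of whose reactions preserve
the number of molecules, and a positive analytic initial value for which no
mild solution reaches a certain finite time. The reaction term of every
renormalized solution even fails to belong to $L^p$ for some $p<1$.
The divergence occurs in components that stay in an invariant rectangle. It is
caused by a cooperative subsystem that amplifies small pulses by an unbounded
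factor in $L^1$ while dissipating entropy. The time-dependent rate factors of
this subsystem are generated exactly by finitely many catalysts of an
autonomous network, by means of Krivine's Positivstellensatz.

\smallskip\noindent
\textbf{Mathematics Subject Classification (2020).} Primary 35K57;
Secondary 35A01, 35B51, 47J35, 92E20
\end{abstract}

\section{Introduction}\label{s:intro}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain, let $I$ be a finite set
of species with diffusion coefficients $D_i>0$, and put
$X=L^1(\Omega;\R^I)$. The operator $A$ with components $-D_i\Delta$, under
no-flux boundary conditions, is $m$-accretive in $X$. We study
\begin{equation}\label{ivp}
 u'(t)+Au(t)=f(u(t)),\qquad u(0)=u^0,
\end{equation}
with the reaction term
\begin{equation}\label{kinetics}
 f(u)=\sum_r c_r\bigl((u/e)^{\alpha_r}-(u/e)^{\beta_r}\bigr)(\beta_r-\alpha_r).
\end{equation}
The sum is finite, $c_r>0$, $\alpha_r,\beta_r\in\mathbb N_0^I$,
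$e\in(0,\infty)^I$, and $(u/e)^\alpha=\prod_i(u_i/e_i)^{\alpha_i}$. This is the
general form of mass-action kinetics for reversible reactions
$\alpha_r\rl\beta_r$ in detailed balance at the equilibrium $e$. By a
\emph{network} we always mean one of this form. It is \emph{equimolar} if
$\sum_i\alpha_{r,i}=\sum_i\beta_{r,i}$ for all $r$, so that $\sum_if_i=0$.

A \emph{mild solution} on $[0,T]$ is a nonnegative $u\in C([0,T];X)$ with
$f(u)\in L^1(0,T;X)$ that satisfies the variation-of-constants formula. This
is the solution concept of the theory of accretive evolutions. In the
reaction--diffusion literature such functions are called weak solutions
\cite{Pi10}.

Viability theory provides mild solutions as long as a moving rectangle
confines the concentrations \cite{Bo26}. Beyond that time one has to rely on
conservation of mass and dissipation of entropy. We prove that these laws do
not suffice, even for the kinetics \eqref{kinetics}.
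Theorem~\ref{main} gives, for any $d_1\neq d_2$, an equimolar network with $31$
species and $D_i\in\{d_1,d_2\}$, together with a positive analytic initial
value on an interval, whose classical solution satisfies
\begin{equation}\label{divergence}
 \int_0^T\!\!\int_\Omega|f(u)|^p\,dx\,dt=\infty
 \qquad\text{for some }T<\infty\text{ and some }p<1.
\end{equation}
No mild solution exists on $[0,T]$. The result carries over to cylinders in
all dimensions.

Unboundedness of the solution is far from sufficient for \eqref{divergence}.
Entropy dissipation bounds the flux of each reaction in $L^1$ on the set where
its forward and backward rates differ by a factor of at least two. A
nonintegrable flux can therefore only be carried by a reaction close to
equilibrium, where the kinetics is a symmetric damping to first order.

The construction has two parts. The first
(Sections~\ref{s:profile} and~\ref{s:coop}) shows that such a damping, combined
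with unequal diffusion, can make the $L^1$-norm of a spreading pulse grow like
a power of time. A sequence of pulses of summable size then produces a
nonintegrable flux. This requires prescribed rate factors $k_r(t,x)$ that
oscillate ever faster as $t\uparrow T$. The second part
(Sections~\ref{s:supply} and~\ref{s:real}) produces these factors within a
closed system. They are written as polynomials, with nonnegative coefficients,
in the components of an explicit solution of another equimolar network. The
species of that network then act as catalysts.

\medskip
\noindent
\textit{Invariant rectangles and classical solutions.}
Bothe \cite[Section~12]{Bo26} treats quasipositive Carath\'eodory reaction
rates and general $m$-$T$-accretive diffusion, and obtains mild solutions on
the interval of existence of an upper envelope equation. For linear diffusion,
global classical solutions are known for quadratic rates
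\cite{CGV19,FMT20,So18}, for cubic rates in one dimension \cite{GV10,STY}, for
certain networks of triangular structure \cite{BoRo15}, and for diffusion
coefficients that are close in terms of the order of the reactions
\cite{CDF14}. Regularization by noise is studied in \cite{AKT26}.

\medskip
\noindent
\textit{Weak and renormalized solutions.}
Global weak solutions exist whenever the reaction terms obey an a priori bound
in $L^1$ \cite{Pi03}, in particular in the quadratic case \cite{DFPV07}; see
the survey \cite{Pi10}. Fischer \cite{Fi15} obtained global renormalized
solutions without a growth restriction; see \cite{HT26} for a recent extension.
In \cite{Fi17} he proved weak--strong uniqueness and recorded two open
questions: whether global weak solutions exist, at least for smooth data, and
whether a renormalized solution can have a nonintegrable reaction term.
Theorem~\ref{main} answers both, within the class of mass-action systems.

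\medskip
\noindent
\textit{Explicit singular solutions and polynomial realization.}
Pierre and Schmitt \cite{PS97,PS23} constructed unbounded solutions of
mass-dissipating systems by prescribing functions of $T-t$ and $|x|^2$ and
fitting the nonlinearity afterwards. Their self-similar singularities have
integrable reaction terms. Section~\ref{s:supply} follows this inverse
approach and borrows their type of ansatz. Polynomial equations are classically
obtained by adjoining auxiliary unknowns \cite{Ke81}, and their realization by
reaction networks goes back to \cite{HT81}. To obtain positive rate constants in
detailed balance we use a theorem of Krivine \cite{Kr64}.

\section{Preliminaries}\label{s:prel}
Positivity of a vector always means strict positivity of all components. The
letters $c$ and $C$ denote positive constants, and $a\asymp b$ means
$ca\leq b\leq Ca$.

\subsection{Forces, fluxes, and catalysts}
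The \emph{force} of a reaction $\alpha\rl\beta$ is
$F(u)=(u/e)^\alpha-(u/e)^\beta$. If it runs with the \emph{rate factor}
$k\geq0$, its \emph{flux} is $kF$, and it contributes $kF(\beta-\alpha)$ to the
reaction term. A polynomial in $u$ is \emph{catalytic} if its coefficients are
nonnegative. Catalytic rate factors do not lead out of the class
\eqref{kinetics}: a monomial $u^\zeta$ corresponds to the reaction
$\alpha+\zeta\rl\beta+\zeta$, which is equimolar if $\alpha\rl\beta$ is.

\begin{lemma}[Fluxes do not cancel]\label{no-cancel}
For finitely many reactions $\alpha_r\rl\beta_r$ with a common equilibrium $e$
there is $c>0$ such that
\[
 \Bigl|\sum_rk_rF_r(u)(\beta_r-\alpha_r)\Bigr|\geq c\sum_rk_r|F_r(u)|
 \qquad\text{for all positive }u\text{ and all }k_r\geq0.
\]
\end{lemma}

\begin{proof}
The vectors $\operatorname{sign}(F_r(u))(\beta_r-\alpha_r)$ with $F_r(u)\neq0$
have negative inner product with $\log(u/e)$. Their convex hull therefore has
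positive distance from the origin. Only finitely many such hulls occur.
\end{proof}

\subsection{Mild solutions and weak--strong uniqueness}
Following \cite{Fi17}, a \emph{weak solution} on $[0,T)$ is a nonnegative
$u\in L^\infty_{\rm loc}([0,T);X)$ with $f(u)\in L^1_{\rm loc}([0,T);X)$ and
$\sqrt{u_i}\in L^2_{\rm loc}([0,T);H^1(\Omega))$ that satisfies the variational
form of \eqref{ivp} for test functions smooth up to the boundary. A
\emph{renormalized solution} need not have an integrable reaction term. It
satisfies the equation for $\xi(u)$ given by the chain rule, for all smooth
$\xi$ with compactly supported derivative.

\begin{proposition}[Fischer \cite{Fi15,Fi17}]\label{fischer}
Let $f$ be given by \eqref{kinetics}, and let $u^0$ be bounded and
nonnegative. Then \eqref{ivp} has a global renormalized solution. If it has a
positive classical solution $\bar u\in C^\infty([0,T)\times\overline\Omega)$,
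then every weak and every renormalized solution coincides with $\bar u$ on
$[0,T)$.
\end{proposition}

Mild solutions are not assumed to satisfy a gradient estimate. We derive one,
using Fischer's device of a slowly varying function of the total concentration.

\begin{proposition}\label{mild-weak}
For an equimolar network and bounded $u^0$, every mild solution on $[0,T]$ is
a weak solution on $[0,T)$.
\end{proposition}

\begin{proof}
For positive $z\in\R^I$ put $U=\sum_iz_i$ and
$H=\sum_iz_i\log(z_i/(e_iU))$. Then $\partial_iH=\log(z_i/(e_iU))$ and
$|H|+\sum_iz_i(\partial_iH)^2\leq CU$. For $M\geq1$ and
$0<\vartheta<\min\{1,2/n\}$ let $\chi(U)=(1+U/M)^{-\vartheta}$. Define
$\Psi\geq0$ by $\Psi''=\chi/U$ and $\Psi(1)=\Psi'(1)=0$, and set
$E=\chi H+\Psi$. Then
\[
 \partial_{ij}E=\chi\,\delta_{ij}/z_i+\chi'(\partial_iH+\partial_jH)+\chi''H,
 \qquad U|\chi'|+U^2|\chi''|\leq3\vartheta\chi.
\]
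By the Cauchy--Schwarz inequality we can fix $\vartheta$, independently of $M$,
such that
\[
 \sum_{i,j}D_i\,\partial_{ij}E\;\xi_i\cdot\xi_j\geq c\chi\sum_i|\xi_i|^2/z_i
 \qquad\text{for all }\xi_i\in\R^n.
\]
Uniformly in $M$, we have $E\geq-CU$, and $E$ is bounded on bounded sets. For
fixed $M$ and $\varepsilon\in(0,1]$, the gradient of $E$ is bounded on
$\{z\geq\varepsilon e\}$.

Let $S$ be the Neumann heat semigroup and $h>0$. The bounded function
$z=S(h)u+\varepsilon e$ is a strong solution of $z'+Az=S(h)f(u)$. Testing with
$\nabla E(z)$ gives
\begin{equation}\label{tested}
 c\iint\chi\sum_i|\nabla\sqrt{z_i}|^2\leq C+\iint\nabla E(z)\cdot S(h)f(u),
\end{equation}
where the integrals extend over $(0,T)\times\Omega$ and $c,C$ are independent
of $h,\varepsilon,M$. Since $\sum_if_i=0$, the last integral tends, as
$h\downarrow0$, to
\begin{equation}\label{reaction-limit}
 \iint\chi\bigl(U(u+\varepsilon e)\bigr)\sum_if_i(u)\log r_i,
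 \qquad r_i:=u_i/e_i+\varepsilon.
\end{equation}
Let $l$ be the degree of $f$ and now write $U=U(u)$, so that
$f_i(u)\geq-Cu_i(1+U)^l$. Where $r_i\geq(1+U)^{-2l}$, the $i$th term of the
integrand is at most $C_M|f_i(u)|$. Elsewhere it is at most
$C(1+U)^lr_i|\log r_i|\leq C$. Moreover,
$\sum_if_i(u+\varepsilon e)\log r_i\leq0$, and
$f(u+\varepsilon e)-f(u)=O(\varepsilon)$ pointwise. By Fatou's lemma, the upper
limit of \eqref{reaction-limit} as $\varepsilon\downarrow0$ is nonpositive.

We can thus choose $M_k\to\infty$ and $\varepsilon_k,h_k\to0$ such that the
left-hand side of \eqref{tested} stays bounded. Write $z^k,\chi_k$ for the
corresponding functions. The $L^1$--$L^{1+\vartheta}$ estimate for $S$ shows
that $u\in L^{1+\vartheta}((0,T)\times\Omega)$, and $z^k\to u$ in this space. By
Vitali's theorem, $\chi_k^{-1/2}\to1$ and
$(z_i^k/\chi_k)^{1/2}\to\sqrt{u_i}$ in $L^2$. A subsequence of
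$\chi_k^{1/2}\nabla(z_i^k)^{1/2}$ converges weakly in $L^2$. It follows that
$\nabla\sqrt{u_i}\in L^2$ and that $\nabla z_i^k\to\nabla u_i$ weakly in $L^1$
along this subsequence. The variational identity for $z^k$ therefore passes to
the limit.
\end{proof}

\subsection{Archimedean semirings}
Let $\mathcal A$ be a commutative real algebra with unit. A \emph{semiring}
$\mathcal P\subset\mathcal A$ is a set that contains the nonnegative constants
and is closed under sums and products. It is \emph{Archimedean} if, for every
$a\in\mathcal A$, there is a constant $c$ with $c\pm a\in\mathcal P$. It is
enough to check this for a set of generators of $\mathcal A$, because
\[
 2(cc'\pm aa')=(c\pm a)(c'+a')+(c\mp a)(c'-a').
\]

\begin{proposition}[Krivine \cite{Kr64}; see also {\cite[Chapter~5]{Ma08}}]
\label{krivine}
Let $\mathcal P\subset\mathcal A$ be an Archimedean semiring and
$a\in\mathcal A$. If $\varphi(a)>0$ for every unital algebra homomorphism
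$\varphi:\mathcal A\to\R$ that is nonnegative on $\mathcal P$, then
$a\in\mathcal P$.
\end{proposition}

\subsection{Normalization}
A linear change of time multiplies all diffusion coefficients and rate constants
by a common factor. In Sections~\ref{s:profile}--\ref{s:real} we therefore
assume $0<d_2<d_1\leq1/100$. We work on $Q=[-1,0)\times\T$, where
$\T=\R/2\pi\mathbb Z$, and put
\[
 L_i=\partial_t-d_i\partial_x^2,\qquad y=2(1-\cos x),\qquad\sigma=y-t.
\]
Thus $0<\sigma\leq5$ on $Q$. On functions of $(t,y)$,
\begin{equation}\label{L-in-y}
 L_i=\partial_t-d_i\bigl(y(4-y)\partial_y^2+(2-y)\partial_y\bigr).
\end{equation}

\section{A self-similar subsolution with growing mass}\label{s:profile}
Let $\gamma_1=(-1,2)$, $\gamma_2=(2,-1)$, and $\gamma_3=(-1,0)$. Near
equilibrium, reactions with these stoichiometric vectors lead to the linear
system
\[
 L_iv_i+\sum_{r=1}^3k_r(\gamma_r\cdot v)\gamma_{r,i}=0,\qquad i=1,2.
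\]
For $k_r\geq0$ it is cooperative and decreases the $L^2$-norm. We look for a
subsolution $t^{\kappa-1/2}\phi(x/\sqrt t)$ with $\kappa>0$; the mass of its
positive part grows like $t^\kappa$. Put
\[
 \mathcal L_i=-d_i\partial_\xi^2-\tfrac\xi2\partial_\xi-\tfrac12,\qquad
 \zeta(\xi)=(1-\xi^2,\xi^2,0).
\]
For a polynomial $p$ on $\R^3$ and $\zeta\neq0$, write
$\widehat p(\zeta)=|\zeta|^{-1}p(\zeta/|\zeta|)$.

\begin{lemma}[Amplifying profile]\label{profile}
There are $\kappa\in(0,1/2)$, $\xi_0>0$, an even function
$\phi\in C^\infty(\R;\R^2)$, and polynomials $p_1,p_2,p_3$, positive on
$\Sph^2$, such that $\phi_1(0)>0$ and, for $i=1,2$, one has $\phi_i(\xi_0)<0$
and
\begin{equation}\label{profile-inequality}
 (\mathcal L_i+\kappa)\phi_i
 +\sum_{r=1}^3\widehat p_r(\zeta(\xi))(\gamma_r\cdot\phi^+)\gamma_{r,i}<0
 \qquad\text{for all }|\xi|\leq\xi_0.
\end{equation}
\end{lemma}

\begin{proof}
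The functions $G_1=\exp(-\xi^2/4d_1)$ and $G_2=3\exp(-\xi^2/4d_2)$ satisfy
$\mathcal L_iG_i=0$. We have $\gamma_2\cdot G<0$ near $0$ and, since $d_2<d_1$,
$\gamma_1\cdot G<0$ for large $|\xi|$. Choose even functions
$0\leq b_r\in C_c^\infty(\R)$ with $\int b_r\,\gamma_r\cdot G\,d\xi=-1$ for
$r=1,2$. Then
\[
 h:=-\sum_{r=1}^2b_r(\gamma_r\cdot G)\gamma_r
 \quad\text{satisfies}\quad
 \int_\R h\,d\xi=\gamma_1+\gamma_2=(1,1).
\]
Define
\[
 H_i(\xi)=\int_0^\xi\Bigl(h_i(s)-\frac1{\pi(1+s^2)}\Bigr)ds,\qquad
 \psi_i(\xi)=-\frac{G_i(\xi)}{d_i}\int_0^\xi\frac{H_i(s)}{G_i(s)}\,ds.
\]
The function $\psi_i$ is even, and
$\mathcal L_i\psi_i=-(d_iG_i(\psi_i/G_i)')'=H_i'$. For large $\xi$ we have
$H_i=\frac12-\frac1\pi\arctan\xi\geq c/\xi$. Hence $\psi_i/G_i\to-\infty$ as
$|\xi|\to\infty$.

Let $\phi=G+\varepsilon\psi$. For small $\varepsilon>0$, it is positive at $0$
and on the supports of $b_1,b_2$, and
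\[
 \mathcal L_i\phi_i+\sum_{r=1}^2\varepsilon b_r(\gamma_r\cdot\phi^+)\gamma_{r,i}
 =-\frac{\varepsilon}{\pi(1+\xi^2)}
 +\varepsilon^2\sum_{r=1}^2b_r(\gamma_r\cdot\psi)\gamma_{r,i}<0
 \qquad\text{on }\R.
\]
Fix such an $\varepsilon$, and then $\xi_0$ with $\phi_i(\xi_0)<0$ for $i=1,2$.
Put $b_3=0$. The map $\xi\mapsto\zeta(\xi)/|\zeta(\xi)|$ is injective on
$[0,\xi_0]$. By the theorems of Tietze and Weierstrass, each $\varepsilon b_r$
is a uniform limit on $[-\xi_0,\xi_0]$ of functions $\widehat p_r\circ\zeta$
with $p_r>0$ on $\Sph^2$. The strict inequality persists on this compact
interval for close approximations and small $\kappa>0$.
\end{proof}

\section{A cooperative system with nonintegrable flux}\label{s:coop}
Fix the objects of Lemma~\ref{profile} and an integer $\nu\geq2/\kappa$, and
put $\mu=2\nu+2$. On $Q$ define
\begin{equation}\label{R-omega}
 \Theta(\sigma)=\frac{\sigma^{\nu+1}}{\nu}\sin(\sigma^{-\nu}),\qquad
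 R=\bigl|(\Theta,y,\sigma^\mu)\bigr|,\qquad
 \omega=\frac{(\Theta,y,\sigma^\mu)}{R}\in\Sph^2.
\end{equation}
With a constant $\varepsilon_0>0$ to be chosen, the rate factors are
\begin{equation}\label{factors}
 k_0=\varepsilon_0\sigma^\mu R^{-2},\qquad
 k_r=p_r(\omega)R^{-1}\quad\text{for }r=1,2,3.
\end{equation}
They are smooth and positive on $Q$. They peak near the points $(-\tau_j,0)$,
where
\[
 \tau_j=(\pi j)^{-1/\nu},\qquad
 \lambda_j:=\tau_j^{\nu+1}\asymp\tau_j-\tau_{j+1},\qquad
 \tau_j^\mu=\lambda_j^2.
\]
Constants in this section are independent of $j$.

Let $\Phi(a,b)=a-2b+ab^2$ and, for $v=(v_1,v_2)$,
\[
 g(t,x,v)=k_1\Phi(v_1,v_2)\gamma_1+k_2\Phi(v_2,v_1)\gamma_2+k_3v_1\gamma_3.
\]
On $[0,1]^2$ we have $\partial_a\Phi\geq0\geq\partial_b\Phi$. Thus $g$ is
quasimonotone there: $g_1$ is nondecreasing in $v_2$, and $g_2$ in $v_1$.
Moreover,
\begin{equation}\label{linearization}
 g=-\sum_{r=1}^3k_r(\gamma_r\cdot v)\gamma_r+O\bigl((k_1+k_2)|v|^3\bigr),
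 \qquad g_i\geq-4(k_1+k_2+k_3)v_i.
\end{equation}
We couple $v$ to a reservoir $v_0$ and consider
\begin{equation}\label{coop}
 \begin{aligned}
 L_iv_i&=g_i(t,x,v)+k_0(v_0-v_i),& v_i(-1,\cdot)&=0,\qquad i=1,2,\\
 L_1v_0&=-k_0(2v_0-v_1-v_2),& v_0(-1,\cdot)&=1/2.
 \end{aligned}
\end{equation}

\begin{lemma}[The reservoir is not exhausted]\label{reservoir}
Problem \eqref{coop} has a smooth solution on $Q$, even in $x$, with values in
$[0,1)^3$. If $\varepsilon_0$ is small, then $v_0\geq1/4$ on $Q$.
\end{lemma}

\begin{proof}
We have $\Phi(0,b)\leq0\leq\Phi(a,0)$ and $\Phi(a,1)\leq0\leq\Phi(1,b)$ for
$a,b\in[0,1]$. The right-hand side is therefore subtangential to $[0,1]^3$, and
this cube is invariant. Hence the unique classical solution exists on $Q$. It is
even by uniqueness. The maximum principle, applied to $1-v_i$, gives $v_i<1$.

Since $L_1v_0\geq-2k_0$ and the heat kernel on $\T$ is at most $Ct^{-1/2}$ for
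$t\leq1$, it remains to prove
\begin{equation}\label{kato}
 \sup_{-1<t<0}\int_{-1}^t(t-t')^{-1/2}
 \bigl\|(\sigma^\mu R^{-2})(t',\cdot)\bigr\|_{L^1(\T)}\,dt'<\infty.
\end{equation}
At time $-\tau$ we have $\sigma=\tau+y$, with $y\asymp x^2$ for $|x|\leq\pi$.
As $\Theta$ is Lipschitz continuous, $|\Theta(\tau)|+\tau^\mu+y\leq CR$. Also
$\sigma^\mu\leq C(\tau^\mu+y^2)$. The $L^1$-norm in \eqref{kato} at time $-\tau$
is thus at most $C(1+\Upsilon(\tau))$, where
\[
 \Upsilon(\tau)=\tau^\mu\bigl(|\Theta(\tau)|+\tau^\mu\bigr)^{-3/2}.
\]
The intervals $I_j=\{\tau>0:|\tau^{-\nu}-\pi j|\leq\pi/2\}$, $j\geq1$, have
length $|I_j|\asymp\lambda_j$, and $\Upsilon$ is bounded on the rest of $(0,1]$.
On $I_j$ we have
$\Upsilon\leq C\lambda_j^2(|\tau-\tau_j|+\lambda_j^2)^{-3/2}$. By scaling,
\[
 \int_{I_j}\Upsilon\,d\tau\leq C|I_j|,\qquad
 \int_{I_j}|\tau-\tau'|^{-1/2}\,\Upsilon(\tau)\,d\tau\leq C
 \quad\text{for all }\tau'.
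\]
Given $\tau'\in(0,1)$, use the second estimate for an interval closest to
$\tau'$ and for its neighbours. Adjacent intervals have comparable lengths, so
$|\tau-\tau'|$ varies only by a bounded factor on every other $I_j$. By the
first estimate, these intervals contribute at most
$C\int_0^1|\tau-\tau'|^{-1/2}d\tau$ in total. This proves \eqref{kato}.
\end{proof}

From now on $\varepsilon_0$ is fixed as in Lemma~\ref{reservoir}.

\begin{theorem}[Divergence of the flux]\label{flux}
The solution of \eqref{coop} satisfies
\[
 \iint_Q(k_3v_1)^p\,dx\,dt=\infty
 \qquad\text{for }p=\frac{1+\kappa}{1+2\kappa}<1.
\]
\end{theorem}

\begin{proof}
Let $j$ be even and large, and put $s=t+\tau_j$, so that
$\sigma=\tau_j+y-s$. We have $\Theta(\tau_j)=0$, $\Theta'(\tau_j)=-1$, and
$|\Theta''(\sigma)|\leq C\sigma^{-\nu-1}$. Therefore
\begin{equation}\label{local-form}
 \Theta=s-y+O\bigl((s+y)^2/\lambda_j\bigr),\qquad
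 \sigma^\mu\asymp\lambda_j^2
 \qquad\text{if }0\leq s,y\leq\lambda_j.
\end{equation}
For a large constant $\Lambda$ set $s_0=\Lambda\lambda_j^2$,
$s_1=\lambda_j/\Lambda$, and
\[
 Q_j=\{(t,x):s_0\leq s\leq s_1,\ |x|\leq\xi_0\sqrt s\}.
\]
These are disjoint subsets of $Q$ if $\Lambda$ is large.

\smallskip\noindent
\emph{The subsolution.}
Write $\xi=x/\sqrt s$. By \eqref{local-form} and $y=x^2+O(x^4)$, we have
$(\Theta,y,\sigma^\mu)/s=\zeta(\xi)+O(1/\Lambda)$ on $Q_j$. Consequently,
\begin{equation}\label{rates-local}
 sk_r=\widehat p_r(\zeta(\xi))+O(1/\Lambda)
 \qquad\text{on }Q_j,\quad r=1,2,3.
\end{equation}
Put $w=a(s)\phi(\xi)$ with
$a(s)=\varepsilon_1(s/s_0)^{\kappa-1/2}\leq\varepsilon_1$. Then
$L_iw_i=s^{-1}a(s)(\mathcal L_i+\kappa)\phi_i$. By \eqref{linearization} and
\eqref{rates-local}, the quantity $s\,a(s)^{-1}(L_iw_i-g_i(t,x,w^+))$ differs
from the left-hand side of \eqref{profile-inequality} by
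$O(1/\Lambda+\varepsilon_1^2)$. We fix $\Lambda$ so large that $sk_3\geq c$ on
$Q_j$ and that, for all small $\varepsilon_1$,
\begin{equation}\label{strict-sub}
 L_iw_i<g_i(t,x,w^+),\qquad w_i\leq1/4\qquad\text{on }Q_j,\quad i=1,2.
\end{equation}

\smallskip\noindent
\emph{The initial pulse.}
On the rectangle $0\leq s\leq s_0$, $|x|\leq2\xi_0\sqrt{s_0}$, formula
\eqref{local-form} gives $R\asymp\lambda_j^2$. All four rate factors are thus
comparable to $1/s_0$ there. Lemma~\ref{reservoir} and \eqref{linearization}
yield $s_0L_iv_i+Cv_i\geq c$ for $i=1,2$. For small $c'>0$, the function
\[
 c'\,\frac s{s_0}\Bigl(1-\frac{x^2}{4\xi_0^2s_0}\Bigr)
\]
satisfies the opposite inequality and vanishes on the parabolic boundary.
Hence $v_i\geq3c'/4$ for $s=s_0$ and $|x|\leq\xi_0\sqrt{s_0}$. We fix
$\varepsilon_1$, independently of $j$, so small that \eqref{strict-sub} holds
and $w_i<v_i$ on this segment.

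\smallskip\noindent
\emph{Comparison.}
On the lateral boundary of $Q_j$ we have $w_i<0\leq v_i$. Suppose that
$v_i=w_i$ at some point of $Q_j$ for some $i\in\{1,2\}$, and take such a point
with minimal time. There $v\geq w^+$ and $v_i=w_i^+\leq v_0$. Quasimonotonicity
and \eqref{strict-sub} give
\[
 L_iv_i\leq L_iw_i<g_i(t,x,w^+)\leq g_i(t,x,v)\leq L_iv_i,
\]
a contradiction. Thus $v_1>w_1$ on $Q_j$.

\smallskip\noindent
\emph{Summation.}
Choose $\xi_1\in(0,\xi_0)$ with $\phi_1>0$ on $[-\xi_1,\xi_1]$. The part of
$Q_j$ where $s\geq s_1/2$ and $|\xi|\leq\xi_1$ has measure comparable to
$\lambda_j^{3/2}$. On it, $v_1\geq c\lambda_j^{1/2-\kappa}$ and
$k_3\geq c/\lambda_j$. It follows that
\[
 \iint_{Q_j}(k_3v_1)^p\geq c\lambda_j^{3/2-p(1/2+\kappa)}
 =c(\pi j)^{-(1+1/\nu)(1-\kappa/2)}\geq\frac{c}{\pi j},
\]
because $1/\nu\leq\kappa/2$. The sum over all large even $j$ diverges.
\end{proof}

\begin{remark}[Compatibility with finite resources]
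The $j$th pulse takes an amount of order $\lambda_j$ from the reservoir, and
$\sum_j\lambda_j<\infty$. While its width increases from $\lambda_j$ to
$\lambda_j^{1/2}$, its mass grows to at least $c\lambda_j^{1-\kappa}$, which is
not summable. This growth needs no supply of free energy, since the latter is
quadratic in $v$ near equilibrium.
\end{remark}

\section{An explicit supply network}\label{s:supply}
To generate the factors \eqref{factors} chemically we need an unbounded
concentration and reservoirs that can drive catalysts in both directions. Both
are provided by six explicit functions. For later use of
Proposition~\ref{krivine}, the relevant inequalities must hold on a compact
parameter set that is cut out by the concentrations themselves. This set is
larger than the part corresponding to $Q$.

\subsection{Coordinates at the singular point}
For an integer $m\geq1$ put $\rho=\sigma^{1/m}$ and $\theta=y/\sigma$. Then
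\[
 \sigma=\rho^m,\qquad y=\rho^m\theta,\qquad t=\rho^m(\theta-1),\qquad
 \Gamma:=\theta(4-y)
\]
are polynomials in $(\rho,\theta)$, which we regard as defined on all of $\R^2$.
In these coordinates,
$\sigma\partial_t=-\frac\rho m\partial_\rho+\theta\partial_\theta$ and
$\sigma\partial_y=\frac\rho m\partial_\rho+(1-\theta)\partial_\theta$, and
\eqref{L-in-y} becomes
\begin{equation}\label{L-blown-up}
 \sigma L_i=\sigma\partial_t
 -d_i\Gamma\bigl((\sigma\partial_y)^2-\sigma\partial_y\bigr)
 -d_i(2-y)\sigma\partial_y.
\end{equation}
Hence $\rho^{m-j}L_i(\rho^ja)$ is a polynomial for every polynomial
$a(\rho,\theta)$ and every $j\in\mathbb Z$. With $d=d_1+d_2$ and
$Z=(t+y/d)/\rho$, differentiation gives
\begin{align}
 \rho^{m+1}L_i\rho^{-1}&=\Xi_i/m,\qquad
 \Xi_i:=1+d_i(2-y)-d_i(1+1/m)\Gamma,\label{L-rho}\\
 \rho L_iZ&=1-\frac{d_i(2-y)}d
 +\frac1m\Bigl[\Bigl(\theta-1+\frac\theta d\Bigr)\Xi_i+\frac{2d_i}d\Gamma\Bigr].
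 \notag
\end{align}
Since $2d_2<d<2d_1$, we can fix $m$ so large that
\begin{equation}\label{Z-signs}
 \rho L_2Z>0>\rho L_1Z\qquad\text{on }\{0\}\times[-1,2].
\end{equation}

Fix an integer $M\geq4/d_1$ and define
\[
 h(y)=\frac14\Bigl(1+\frac{y^{2M}}{y^{2M}+4^{2M}}\Bigr),\qquad
 \ell_1=1+\theta,\qquad\ell_2=1-\theta+\theta h(y),\qquad\ell=\ell_1\ell_2,
\]
\[
 B=\{(\rho,\theta)\in\R^2:\rho\geq0,\ \sigma\leq6,\ \ell\geq0\}.
\]
As $1/4\leq h<1/2$, the set $B$ is compact, with $-1\leq\theta\leq2$ and
$-6\leq y\leq12$ on $B$. In particular $|2-y|\leq10$, $|\Gamma|\leq20$, and
$\Xi_1\geq1/2$ on $B$. Points of $Q$ have $0\leq\theta<1$ and correspond to
points of $B$ with $\ell>0$.

Let $\mathcal R$ be the algebra of rational functions of $(\rho,\theta)$ whose
denominator is a power of $y^{2M}+4^{2M}$. By \eqref{L-blown-up},
$L_1(\sigma a)\in\mathcal R$ for all $a\in\mathcal R$. A species cannot be
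consumed where it vanishes. The next lemma describes the constraint
$\ell\geq0$ by a function compatible with this requirement.

\begin{lemma}[A defining function]\label{defining}
There is $a_*\in\mathcal R$, of the same sign as $\ell$ on $\R^2$, such that
$L_1(\sigma a_*)>0$ on $B\cap\{a_*\leq1\}$.
\end{lemma}

\begin{proof}
Put $Y=\sigma\ell=(2y-t)\ell_2=\ell_1(yh(y)-t)$ and $B_0=B\cap\{\ell=0\}$. The
functions $\partial_yY$ and $L_1Y$ belong to $\mathcal R$. At a point of $B_0$
with $\ell_1=0$ we have $\partial_yY=2\ell_2>0$, and $\Gamma<0$ since
$y\leq0$. At a point of $B_0$ with $\ell_2=0$ we have $\theta>1$ and
$\partial_yY=\ell_1(yh)'>0$. There $\Gamma$ vanishes only if $y=4$. In that
case \eqref{L-in-y} and $(yh)'(4)=(3+M)/8$ give
\[
 L_1Y=\ell_1\bigl(-1+2d_1(yh)'(4)\bigr)>0.
\]
For $\lambda>0$ let
$a=\ell\,\bigl(1-\lambda\Gamma\ell+(\lambda\Gamma\ell)^2\bigr)$. The second
factor is positive. By \eqref{L-blown-up},
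\[
 L_1(\sigma a)=L_1Y+2d_1\lambda\Gamma^2(\partial_yY)^2\qquad\text{on }B_0.
\]
By compactness, this is positive on $B_0$ for large $\lambda$, and then also
near $B_0$. A large multiple of $a$ has the required properties.
\end{proof}

\subsection{Concentrations, forces, and fluxes}
Consider six species $\sU_1,\sU_2,\sW,\sH,\sP,\sV$. The species $\sU_2$ has
diffusion coefficient $d_2$, and the others have $d_1$. For constants
$b>1$ and $\varepsilon,\eta,M_0>0$ we prescribe
\begin{equation}\label{supply}
\begin{aligned}
 u_\sW&=\varepsilon/\rho,& u_\sH&=b,& u_{\sU_1}&=L_2Z+M_0-u_\sW-u_\sV,\\
 u_\sV&=6-\sigma,& u_\sP&=1,& u_{\sU_2}&=-L_1Z+M_0,
\end{aligned}
\end{equation}
and the equilibrium values $e_{\sU_1}=e_{\sU_2}=\eta$, $e_\sW=\varepsilon$,
$e_\sH=e_\sP=1$, $e_\sV=12$. Let $Lu$ be the vector obtained by applying the
respective heat operator to each component. Its components sum to zero, because
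$L_1$ and $L_2$ commute.

We use the following equimolar reactions, numbered from $1$ to $5$:
\begin{equation}\label{supply-reactions}
\begin{gathered}
 (K+1)\sU_1\rl K\sU_2+\sW,\qquad(K+1)\sU_2\rl K\sU_1+\sW,\\
 \sU_1\rl\sH,\qquad\sH\rl\sP,\qquad\sP\rl\sV.
\end{gathered}
\end{equation}
Every vector $q\in\R^6$ with zero sum is produced by them with the fluxes
\begin{equation}\label{supply-fluxes}
\begin{gathered}
 J_1(q)=\frac{(K+1)q_\sW+q_{\sU_2}}{2K+1},\qquad
 J_2(q)=\frac{Kq_\sW-q_{\sU_2}}{2K+1},\\
 J_3(q)=q_\sV+q_\sP+q_\sH,\qquad J_4(q)=q_\sV+q_\sP,\qquad J_5(q)=q_\sV.
\end{gathered}
\end{equation}

\begin{lemma}[Positivity of forces and fluxes]\label{supply-lemma}
For every $b>1$, the constants $\varepsilon,M_0,\eta$ and $K\in\mathbb N$ can be
chosen such that the following polynomials are positive on $B$:
\begin{enumerate}
\item[(a)] $\rho u_{\sU_1}$ and $\rho u_{\sU_2}$;
\item[(b)] $\rho^{m+1}J_r(Lu)$ for $r=1,2$, and $J_r(Lu)$ for $r=3,4,5$;
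\item[(c)] $\rho^{K+1}F_1$, $\rho^{K+1}F_2$, $\rho F_3$, $F_4$, and $F_5$, where
$F_r$ are the forces of \eqref{supply-reactions}.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Z-signs}, (a) holds on $B\cap\{\rho=0\}$ for small $\varepsilon$. It
then holds on $B$ for large $M_0$. By \eqref{L-rho},
$\rho^{m+1}L_1u_\sW\geq\varepsilon/(2m)$ on $B$, while the polynomial
$\rho^{m+1}L_2u_{\sU_2}$ is bounded there. This gives (b) for $r=1,2$ if $K$ is
large. The other three fluxes equal $L_1u_\sV=1+d_1(2-y)>0$. Finally,
\[
 (\eta\rho)^{K+1}F_1=(\rho u_{\sU_1})^{K+1}-\eta(\rho u_{\sU_2})^K,\qquad
 \eta\rho F_3=\rho u_{\sU_1}-\eta b\rho,
\]
and $F_2$ is analogous to $F_1$. These are positive on $B$ for small $\eta$.
Also $F_4=b-1$ and $F_5=(6+\sigma)/12$.
\end{proof}

\section{Realization of the rate factors by catalysts}\label{s:real}
We add catalysts to the supply network. Their concentrations vanish to high
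order at the singular point, so that their rapid oscillations need only bounded
fluxes. The rate factors that sustain all species, including the catalysts
themselves, are then recovered from Proposition~\ref{krivine}.

\begin{theorem}[Autonomous realization]\label{realization}
There are an equimolar network with $25$ species and diffusion coefficients in
$\{d_1,d_2\}$, and a positive real-analytic solution $u$ of the associated
reaction--diffusion system on $Q$, even in $x$, such that each of the functions
$k_0,\ldots,k_3$ in \eqref{factors} is a catalytic polynomial in $u$.
\end{theorem}

\begin{proof}
\emph{The algebra.}
Let $\Sigma=B\times\Sph^1\times\Sph^2\subset\R^7$, with coordinates
$(\rho,\theta,z,\omega)$. The map
\[
 \iota=\bigl(\rho,\theta,\cos\sigma^{-\nu},\sin\sigma^{-\nu},\omega\bigr):
 Q\to\Sigma
\]
is real-analytic and even in $x$. Functions on $\Sigma$ are evaluated on $Q$ by
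composition with $\iota$. Below, positivity is checked on $\Sigma$, whereas
differential identities are needed only on $Q$. On $\Sigma$ define the
polynomials $\Theta=\nu^{-1}\sigma^{\nu+1}z_2$ and
$R=\Theta\omega_1+y\omega_2+\sigma^\mu\omega_3$. On $Q$ they agree with
\eqref{R-omega}, and
\begin{equation}\label{unit}
 \omega_3R=\sigma^\mu\qquad\text{on }Q.
\end{equation}
Choose $R_0>\max_\Sigma|R|$ and $b>\max\{4,R_0,\max_Ba_*\}$, and apply
Lemma~\ref{supply-lemma} with this $b$. Let $\Pi$ be the product of
$y^{2M}+4^{2M}$, $b-R_0\omega_3$, and the five polynomials in
Lemma~\ref{supply-lemma}(c). Each factor is positive on $\Sigma$. Let
$\mathcal A\subset C(\Sigma)$ be the unital algebra generated by the seven
coordinates and $1/\Pi$. It contains $\mathcal R$ and the reciprocals of all
factors of $\Pi$.

For $\partial\in\{\partial_t,\partial_y\}$, each component of
$\sigma^\mu\partial\iota$ is a polynomial in $\iota$. This is clear for
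$\rho,\theta,z$. For $\omega$ it follows from
\[
 \sigma^\mu\partial\omega
 =\omega_3(\mathrm{Id}-\omega\otimes\omega)\,\partial(\Theta,y,\sigma^\mu),
 \qquad\Theta'=\tfrac{\nu+1}\nu\sigma^\nu z_2-z_1.
\]
By \eqref{L-in-y}, every $a\in\mathcal A$ therefore has an
$\widetilde a\in\mathcal A$ with
\begin{equation}\label{closure}
 L_1(\sigma^{3\mu}a)=\sigma^\mu\widetilde a\qquad\text{on }Q.
\end{equation}

\smallskip\noindent
\emph{The catalysts.}
Scale the eight generators of $\mathcal A$ to functions
$\zeta_1,\ldots,\zeta_8$ of modulus at most one. We introduce species
$\sC_0,\ldots,\sC_{18}$ with diffusion coefficient $d_1$ and
\[
 u_{\sC_j}=\delta w_j\sigma^{N_j}a_j,\qquad e_{\sC_j}=\delta w_j.
\]
The constant $\delta>0$ is chosen last. We take $w_j=1$ for $j\leq17$ and
\begin{align*}
 a_0&=R_0\omega_3,&N_0&=3\mu,\\
 \{a_1,\ldots,a_{16}\}&=\{3\pm\zeta_1,\ldots,3\pm\zeta_8\},&
 N_1=\cdots=N_{16}&=3\mu,\\
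 a_{17}&=a_*,&N_{17}&=1,\\
 a_{18}&=3-w_{18}^{-1}\textstyle\sum_{j\leq17}\sigma^{N_j}a_j,&N_{18}&=0.
\end{align*}
Here $w_{18}$ is so large that $2\leq a_{18}\leq4$ on $\Sigma$. Then
$\sum_ju_{\sC_j}$ is constant. Together with \eqref{supply} this defines a
vector $u$ of $25$ positive functions on $Q$.

By \eqref{closure} and Lemma~\ref{defining}, there are $q_j\in\mathcal A$ with
$L_1(\sigma^{N_j}a_j)=q_j$ on $Q$ such that, for $j\geq1$,
\begin{equation}\label{inflow}
 a_j<b\ \text{ on }\Sigma,\qquad q_j>0\ \text{ on }\Sigma\cap\{a_j\leq1\}.
\end{equation}
The second condition is void unless $j=17$.

\smallskip\noindent
\emph{The available rate factors.}
Let $\mathcal P$ be the semiring of all $a\in\mathcal A$ that coincide on $Q$
with a catalytic polynomial in $u$. The function $\rho^{-1}$ is a positive
multiple of $u_\sW$, and $\sigma^{3\mu}$ is a positive multiple of
$u_{\sC_1}+\cdots+u_{\sC_{16}}$. Hence every integer power of $\rho$ is a
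catalytic polynomial in $u$. It follows that $\mathcal P$ contains $\rho$,
$6-\sigma$, and all $a_j$. In particular it contains $3\pm\zeta_l$ for every
$l$, so it is Archimedean.

Let $\varphi:\mathcal A\to\R$ be a unital homomorphism that is nonnegative on
$\mathcal P$. Its values on the coordinates define a point of
$\R^2\times\Sph^1\times\Sph^2$ at which $\Pi\neq0$. On each quotient of a
polynomial by a power of $\Pi$, the map $\varphi$ acts by evaluation at this
point. Since $\rho$, $6-\sigma$, and $a_*$ are nonnegative there, the point
belongs to $\Sigma$. By Proposition~\ref{krivine}, $\mathcal P$ contains every
element of $\mathcal A$ that is positive on $\Sigma$. Consequently,
\begin{equation}\label{available}
 \begin{gathered}
 \rho^j\omega_3^l\,a\ \text{ is a catalytic polynomial in $u$ on $Q$}\\
 \text{for all }j\in\mathbb Z,\ l\in\mathbb N_0,\text{ and }a\in\mathcal A
 \text{ with }a>0\text{ on }\Sigma.
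 \end{gathered}
\end{equation}
By \eqref{unit}, this covers $k_0,\ldots,k_3$. It remains to find reactions,
with rate factors as in \eqref{available}, for which $u$ is a solution.

\smallskip\noindent
\emph{The equations for the catalysts.}
Put $N_0'=4\mu$ and $N_j'=N_j$ for $j\geq1$. For every $j$ we add the equimolar
reactions
\begin{equation}\label{catalyst-reactions}
 \sH+mN_j\sP\rl\sC_j+mN_j\sW,\qquad\sC_j+mN_j'\sW\rl(mN_j'+1)\sP.
\end{equation}
Since $u_\sW/e_\sW=\sigma^{-1/m}$, their forces are $F_j^+=b-a_j$ and
$F_j^-=\sigma^{N_j-N_j'}a_j-1$. The equation for $\sC_j$ holds if their rate
factors satisfy
\begin{equation}\label{catalyst-equation}
 k_j^+F_j^+-k_j^-F_j^-=\delta w_jq_j\qquad\text{on }Q.
\end{equation}
For $j\geq1$ and any $\chi_j\in\mathcal A$, a solution is
\[
 k_j^+=\delta w_j\frac{q_j+\chi_j(a_j-1)}{b-1},\qquad
 k_j^-=\delta w_j\frac{\chi_j(b-a_j)-q_j}{b-1}.
\]
At each point of $\Sigma$, some real value of $\chi_j$ makes both numerators
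positive. Indeed, by \eqref{inflow}, any large value works if $a_j>1$, and a
value slightly above $q_j/(b-a_j)$ works if $a_j\leq1$. The two inequalities are
strict and affine in $\chi_j$. A partition of unity and the Stone--Weierstrass
theorem thus give $\chi_j\in\mathcal A$, independent of $\delta$, with
$k_j^\pm>0$ on $\Sigma$.

For $j=0$, formulas \eqref{unit} and \eqref{closure} give
$\sigma^\mu F_0^-=\omega_3(R_0-R)$ and $q_0=\omega_3R\,\widetilde a_0$ on $Q$.
Hence \eqref{catalyst-equation} holds with
\[
 k_0^-=\delta\chi_0\sigma^\mu,\qquad
 k_0^+=\delta\,\omega_3\,\frac{\chi_0(R_0-R)+R\,\widetilde a_0}{b-R_0\omega_3}.
\]
For a large constant $\chi_0$, the fraction belongs to $\mathcal A$ and is
positive on $\Sigma$. All $k_j^\pm$ are therefore covered by \eqref{available}.

\smallskip\noindent
\emph{The equations for the supply species.}
On $Q$, each flux $k_j^\pm F_j^\pm$ is $\delta$ times an element of $\mathcal A$
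that does not depend on $\delta$. The reactions \eqref{catalyst-reactions} thus
contribute a vector $\delta\bar q$ to the equations of the six supply species,
with $\bar q\in\mathcal A^6$ independent of $\delta$. As these reactions are
equimolar, the components of $\delta\bar q$ sum to
$-L_1\sum_ju_{\sC_j}=0$ on $Q$. The six equations are therefore satisfied if the
reactions \eqref{supply-reactions} have the rate factors
\[
 \bigl(J_r(Lu)-\delta J_r(\bar q)\bigr)/F_r,\qquad r=1,\ldots,5,
\]
with $J_r$ from \eqref{supply-fluxes}. Let $\delta$ be small. By
Lemma~\ref{supply-lemma}(b),(c) and the choice of $\Pi$, each of these factors
is a power of $\rho$ times an element of $\mathcal A$ that is positive on
$\Sigma$. It is catalytic by \eqref{available}. The reactions
\eqref{supply-reactions} and \eqref{catalyst-reactions}, with these catalytic
factors, form the required network.
\end{proof}

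\section{Nonexistence of mild solutions}\label{s:main}
We now drop the normalization of $d_1,d_2$ and combine the two constructions.

\begin{theorem}[Nonexistence under detailed balance]\label{main}
Let $d_1,d_2>0$ be distinct. Let $\Omega$ be a bounded interval, or the product
of such an interval and a bounded Lipschitz domain. Then there are an equimolar
network \eqref{kinetics} with $31$ species and $D_i\in\{d_1,d_2\}$, an initial
value $u^0$ that is positive and real-analytic on $\overline\Omega$, a time
$T>0$, and an exponent $p\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(a)] Problem \eqref{ivp} has a positive classical solution
$u\in C^\infty([0,T)\times\overline\Omega)$. For some species $i$ one has
$0<u_i<2$ and
\[
 \int_0^T\!\!\int_\Omega|f_i(u)|^p\,dx\,dt=\infty.
\]
\item[(b)] There is no mild solution on $[0,T]$, and there is no weak solution
on $[0,T')$ for any $T'>T$.
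\item[(c)] Global renormalized solutions exist, and each of them satisfies
\eqref{divergence}.
\end{enumerate}
\end{theorem}

\begin{proof}
After relabelling and affine changes of $x$ and $t$, we may assume that the
interval is $(-\pi,\pi)$, that $0<d_2<d_1\leq1/100$, and that time runs through
$[-1,0)$. Smooth even functions on $\T$ satisfy the no-flux condition at
$\pm\pi$. On a product domain we extend all functions constantly in the
remaining variables.

Add to the network of Theorem~\ref{realization} six species $\sA_i^\pm$,
$i=0,1,2$, with equilibrium values $1$. Their diffusion coefficient is $d_1$ for
$i=0,1$ and $d_2$ for $i=2$. Add the equimolar reactions
\begin{align*}
 \sA_0^++\sA_i^-&\rl\sA_0^-+\sA_i^+\quad(i=1,2)&&\text{with rate factor }k_0/2,\\
 \sA_1^++2\sA_2^-&\rl\sA_1^-+2\sA_2^+&&\text{with rate factor }k_1/2,\\
 \sA_2^++2\sA_1^-&\rl\sA_2^-+2\sA_1^+&&\text{with rate factor }k_2/2,\\
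 \sA_1^+&\rl\sA_1^-&&\text{with rate factor }k_3/2,
\end{align*}
where $k_0,\ldots,k_3$ now stand for the catalytic polynomials of
Theorem~\ref{realization}. The result is an equimolar network of the form
\eqref{kinetics}. The first $25$ species enter the new reactions only as
catalysts, so their equations are unchanged.

Set $u_{\sA_i^\pm}=1\pm v_i$, with the solution of \eqref{coop}. These functions
take values in $(0,2)$ and are constant at the initial time. The forces of the
new reactions are
\[
 2(v_0-v_i),\qquad2\Phi(v_1,v_2),\qquad2\Phi(v_2,v_1),\qquad2v_1.
\]
The six new equations thus reduce to \eqref{coop}, and we obtain a positive
classical solution on $Q$. Lemma~\ref{no-cancel}, applied to the five new
reactions, shows that the six new components of $f(u)$ have total modulus at
least $ck_3v_1$. Theorem~\ref{flux} now proves (a).

By Propositions~\ref{fischer} and~\ref{mild-weak}, every renormalized solution,
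and every solution as in (b), coincides with $u$ on $[0,T)$. This gives (c).
It also gives (b), since $L^1\subset L^p$ on a set of finite measure.
\end{proof}

\begin{corollary}[Dichotomy for the diffusion coefficients]\label{dichotomy}
Let $\Omega$ be as in Theorem~\ref{main} and let
$\emptyset\neq\mathcal D\subset(0,\infty)$. Problem \eqref{ivp} has a global
mild solution for every equimolar network with $D_i\in\mathcal D$ and every
smooth positive initial value if and only if $\mathcal D$ has only one element.
\end{corollary}

\begin{proof}
If all $D_i$ coincide, $\sum_iu_i$ solves the heat equation. The local classical
solution is then bounded and hence global. The converse is Theorem~\ref{main}.
\end{proof}

\begin{remark}[Integrable bounds for the forcing]
The viability theorems in \cite{Bo26} and the existence theorem for weak
solutions in \cite{Pi03} rest on an integrable bound for the forcing.
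Theorem~\ref{main} shows that no such bound follows from conservation of mass
and detailed balance, although here the semigroup is linear and compact. Since
$p<1$, estimates in weak $L^1$ fail as well. A global theory for the class
\eqref{kinetics} must therefore use a solution concept that admits
nonintegrable reaction terms, as renormalized solutions do.
\end{remark}

\begin{remark}[Scope of the construction]
The proof gives no useful bound for the order or the number of the reactions.
By \cite{CDF14}, the order must become large as $d_1/d_2\to1$. The initial
values of the first $25$ species are chosen exactly, and no stability under
their perturbation is claimed. We also leave open the smallest order at which
mild solutions can cease to exist, and the case of general domains in dimension
$n\geq2$.
\end{remark}

\end{document}
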